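# Diffraction by a Penetrable Polygon: Validity and Failure of the Geometrical Theory of Diffraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study high-frequency scattering of a plane wave by a lossless penetrable convex polygon with refractive index $n>1$, arbitrary contrast, and angles that are rational multiples of $\pi$ with least common denominator $N$. Keller's geometrical theory of diffraction predicts the far field as a series built from ray tracing and the diffraction coefficient of the penetrable wedge. For almost every incident angle, we determine the error of this prediction. In mean square over any frequency window of fixed length, it is asymptotically equal to the energy that the corners diffract into rays trapped by total internal reflection. It follows that Keller's series is asymptotically correct if and only if $n\sin(\pi/2N)\le1$. Above this threshold the error is as large as the corner-diffracted waves themselves, and adding finitely many further rays cannot remove it.

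## 1 Introduction

The penetrable wedge owes its importance to an expectation. According to Keller's geometrical theory of diffraction (GTD) [8], its diffraction coefficient, combined with ray tracing, should give the high-frequency field scattered by a transparent polygon, such as the cross-section of an ice crystal. The present article decides when this expectation is correct, for convex polygons with rational angles.

Much is known about the wedge itself. Mokeeva [15] proves a limiting absorption principle, and Babich and Mokeeva [2] solve the plane-wave problem with a radiation condition imposed after subtraction of the geometrical optics field. Both works are in the tradition of the spectral-function method of Croisille and Lebeau [4]. For the right-angled no-contrast wedge, Kunz and Assier continue the two-complex-variable spectral functions analytically in [9], and recover the cylindrical and lateral waves in [10].

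Much less is known about polygons. In the sound-soft convex case, Chandler-Wilde and Langdon [3] give a rigorous description of the high-frequency solution. In the penetrable case, Groth, Hewett and Langdon [5, 6] build an effective numerical method from beam tracing and corner-diffracted waves, but their ansatz is heuristic. To our knowledge, no theorem identifies the corner-diffracted field of a penetrable polygon.

The main obstacle is total internal reflection. It produces long-lived resonances, which Wiersig [16] and Lebental et al. [12] study in dielectric hexagons and squares. The non-trapping estimates of Moiola and Spence [14] do not apply when $n>1$. The bounds of Lafontaine, Spence and Wunsch [11] hold for most frequencies, but lose too many powers of the wavenumber to resolve a diffracted wave. Two questions therefore remain:

1. Does Keller's series give the far field with an error smaller than the corner-diffracted waves?
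2. If it does not, what is missing?

Theorem 2.4 answers both. The missing part is the energy that the corners send into permanently trapped rays. This energy eventually escapes, at the same order as the singly diffracted field. For a rectangle, GTD is therefore correct exactly when $n\le\sqrt2$, and for a regular hexagon exactly when $n\le2$. Beyond these values, even an exact solution of the wedge problem would not make GTD accurate.

The article is organised as follows. Section 2 formulates the problem and states the main theorem. In Section 3 we continue the spectral functions of a wedge of any convex angle, illuminated from outside or from inside, and obtain the properties of its diffraction coefficient that we need. Section 4 assembles the wedge solutions into an approximate field. Section 5 computes the contribution of the trapped rays and completes the proof. The facts about billiards are proved in Appendix A.

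## 2 The diffraction problem for the penetrable polygon

### 2.1 Formulation of the physical problem

Let $\Omega\subset\mathbb R^2$ be a bounded convex polygon, and let $n>1$ and $\lambda>0$. Put $(a,\nu)=(\lambda,n)$ in $\Omega$ and $(a,\nu)=(1,1)$ outside. The total field $u\in H^1_{\rm loc}(\mathbb R^2)$ satisfies

$$L_ku:=-\nabla\cdot(a\nabla u)-k^2a\nu^2u=0. \tag{2.1}$$

This weak formulation contains the transmission conditions and the edge conditions. The values $\lambda=1$ and $\lambda=n^{-2}$ correspond to the two polarisations of light.

Write $\hat\theta=(\cos\theta,\sin\theta)$. We require $u=e^{-ik\hat\theta_0\cdot x}+u^{\rm sc}$ with $u^{\rm sc}$ outgoing. The problem is uniquely solvable for all $k>0$ (see [14]). The far field $F_k$ is defined by

$$u^{\rm sc}(r\hat\theta)=F_k(\theta)E(kr)+O(r^{-3/2}),\qquad E(t)=\frac{e^{i(t+\pi/4)}}{\sqrt{8\pi t}}. \tag{2.2}$$

In this normalisation a wave diffracted by one corner has size of order one. Norms of functions of an angle are $L^2$ norms unless stated otherwise.

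### 2.2 Rays and trapped directions

Consider a plane wave in $\Omega$ that meets a side with tangential wavenumber $kp$. Put $q_\nu=\sqrt{\nu^2-p^2}$, where $q_1=i\kappa$ with $\kappa>0$ if $|p|>1$. The reflection and transmission coefficients are

$$R=\frac{\lambda q_n-q_1}{\lambda q_n+q_1}\qquad\text{and}\qquad 1+R. \tag{2.3}$$

For a wave arriving from outside they are $-R$ and $1-R$. We have $|R|<1$ if $|p|<1$, and $|R|=1$ otherwise.

We assume throughout that the angles of $\Omega$ are multiples of $\pi/N$, with $N$ minimal, and that one side is horizontal. The linear reflections in the sides generate a dihedral group $G$ of order $2N$. The directions along a billiard trajectory lie in one $G$-orbit.

The $G$-images of the normal lines to the sides are the lines with directions in $\Lambda=\pi/2+(\pi/N)\mathbb Z$. (For even $N$, minimality ensures that both conjugacy classes of mirrors occur among the sides.) Hence every reflection is total for a trajectory whose direction lies in the *trapped set*

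$$T=\{\alpha:\ \operatorname{dist}(\alpha,\Lambda)>\arcsin(1/n)\}. \tag{2.4}$$

This set is non-empty if and only if $n\sin(\pi/2N)>1$.

Let $Z_m$ be the smallest set of directions, invariant under $G$ and under reversal, that contains:

- the directions of all trajectories joining two vertices with at most $m$ reflections;
- the directions for which $q_n=0$, $q_1=0$ or $R=0$ at some side.

**Lemma 2.1.**

(a) A trajectory with $m$ reflections has length between $cm-C$ and $C(m+1)$.

(b) There is an $s$ such that $|Z_m|\le C(1+m)^s$.

(c) There is an open $G$-invariant set $\mathcal L$, disjoint from $T$ and containing every direction outside $T\cup\bigcup_mZ_m$, with the following property. For each compact subset of $\mathcal L$ there are $C$ and $\rho<1$ such that, along every trajectory starting with a direction in that subset, the product of the first $m$ reflection coefficients has modulus at most $C\rho^m$.

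The proof is in Appendix A.

**Definition 2.2.** The incident angle $\theta_0$ is *generic* if it is not parallel to a side and if every direction $\xi$ obtained by refraction through an illuminated side satisfies

$$\operatorname{dist}(\xi,Z_m)\ge c(1+m)^{-s-2}\quad\text{for all }m \tag{2.5}$$

with some $c>0$.

By Lemma 2.1(b) and the Borel–Cantelli lemma, almost every $\theta_0$ is generic. We fix a generic $\theta_0$. The refracted directions are not in $T$, so they lie in $\mathcal L$.

Ray tracing now gives the geometrical optics field $u^{\rm GO}$. It is a sum of *beams*, that is, plane waves restricted to the regions swept by rays that have met the same sequence of sides. An evanescent wave is restricted to the half-strip normal to the segment that produces it. There are $O(m)$ beams that have undergone $m$ reflections, and their amplitudes are $O(\rho^m)$.

### 2.3 Keller's series and the main theorem

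Let $P$ be a vertex, and let $S_P$ be the open interval of directions pointing from $P$ into $\Omega$. Denote by $D_P(\alpha,\phi)$ the diffraction coefficient of the infinite wedge tangent to $\Omega$ at $P$, for a unit plane wave arriving from the direction $\phi$ and observed in the direction $\alpha$. It is normalised so that the cylindrical wave is $a^{-1}D_P\,E(\nu kr)$. It is constructed in Theorem 3.2, and it does not depend on $k$.

Let $\Gamma_P(\theta)$ be the set of rays of the wave $e^{-ik\hat\theta\cdot x}$ that end at $P$ without meeting a vertex earlier. Such a ray either reaches $P$ directly, or enters $\Omega$ and is reflected some number of times. For $\gamma\in\Gamma_P(\theta)$, let $A_\gamma e^{ik\ell_\gamma}$ be the value at $P$ of the plane wave that it carries. Thus $A_\gamma$ is a product of Fresnel coefficients and $\ell_\gamma$ is an optical length. Let $\phi_\gamma$ be the direction pointing from $P$ back along $\gamma$.

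The total amplitude diffracted by $P$ is

$$\mathcal D_P(\alpha;k)=\sum_{\gamma\in\Gamma_P(\theta_0)}A_\gamma e^{ik\ell_\gamma}D_P(\alpha,\phi_\gamma)=\sum_\phi c_{P,\phi}(k)D_P(\alpha,\phi). \tag{2.6}$$

The last sum runs over the finitely many values of $\phi_\gamma$. By Lemma 2.1, the coefficients $c_{P,\phi}$ are holomorphic and bounded in a strip $|\operatorname{Im}k|<2\eta_0$.

For a family $g=(g_P)$ of functions of an angle, put

$$\mathcal K_kg(\theta)=\sum_P\sum_{\gamma\in\Gamma_P(\theta)}A_\gamma e^{ik\ell_\gamma}g_P(\phi_\gamma),\qquad F_k^{\rm GTD}=\mathcal K_k\mathcal D(\cdot\,;k). \tag{2.7}$$

This is *Keller's series*. It sums over all rays with one diffraction and any number of reflections. The geometrical optics beams are included, because they arise from pairs of cancelling poles of the coefficients $D_P$.

**Lemma 2.3.** For real $k$ and almost every $\theta$, the series (2.7) converges absolutely, and

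$$|\mathcal K_kg(\theta)|\le\max(1,\lambda^{-1})\sum_P\sum_\phi|g_P(\phi)|.$$

Here $\phi$ runs over $\theta$ and the finitely many reversed $G$-images of the refractions of $-\hat\theta$.

*Proof.* The indirect rays with a given $\phi_\gamma$ are reversals of initial parts of one trajectory leaving $P$. Let $R_1,R_2,\dots$ be its reflection coefficients. The ray that enters at the $j$th point has $|A_\gamma|=|1-R_j|\prod_{i<j}|R_i|$. Since $q_1\le q_n$, (2.3) gives $|1-R_j|\le\max(1,\lambda^{-1})(1-|R_j|)$. The sum over $j$ then telescopes. ∎

The energy flux diffracted into trapped directions, in the same units as $\|F_k\|^2$, is

$$\mathcal E(k)=\frac1\lambda\sum_P\int_{S_P\cap T}|\mathcal D_P(\alpha;k)|^2\,d\alpha. \tag{2.8}$$

The poles of $\mathcal D_P$ in $S_P$ lie in $\mathcal L$, so $\mathcal E$ is bounded.

**Theorem 2.4.** Let $\Omega$, $n>1$ and $\lambda>0$ be as above, let $\theta_0$ be generic, and let $b>0$. Then the following hold.

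(i) As $K\to\infty$,
$$\int_K^{K+b}\|F_k-F_k^{\rm GTD}\|^2\,dk=\int_K^{K+b}\mathcal E(k)\,dk+o(1).$$

(ii) As $K\to\infty$,
$$\Big\|\int_K^{K+b}(F_k-F_k^{\rm GTD})\,dk\Big\|\to0.$$

(iii) If $n\sin(\pi/2N)\le1$, then $\mathcal E\equiv0$. If $n\sin(\pi/2N)>1$, then $\inf_K\int_K^{K+b}\mathcal E(k)\,dk>0$.

In particular, the mean-square error of Keller's series tends to zero if and only if $n\sin(\pi/2N)\le1$.

Part (ii) says that Keller's series gives the frequency-averaged amplitude correctly for every index. It also shows that the failure above the threshold cannot be repaired.

**Corollary 2.5.** Let $k\mapsto H_k\in L^2(S^1)$ be bounded and uniformly continuous. For example, $H_k$ may be any finite sum of ray terms $h(\theta)e^{ik\ell(\theta)}$ with $h\in L^2$ and $\ell$ real and bounded. Then

$$\int_K^{K+b}\|F_k-F^{\rm GTD}_k-H_k\|^2\,dk=\int_K^{K+b}\big(\mathcal E(k)+\|H_k\|^2\big)\,dk+o(1).$$

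*Proof.* Expand the square. Approximate $H_k$ by step functions in $k$. The cross term then tends to zero by (i) and (ii). ∎

## 3 Analytical continuation of the wedge's spectral functions

In this section $\Omega$ is replaced by a wedge of opening $\beta\in(0,\pi)$, and $(r,\psi)$ are polar coordinates at its tip. We call the interior and the exterior of the wedge its two *sectors*. The method follows [4, 2] and, in spirit, [9]. We give a full proof because we need incidence from inside the wedge, and bounds that hold up to its faces.

### 3.1 Some useful functions

An *amplitude* is a function of the angle that has compact support in the open sectors and is smooth apart from finitely many simple poles $\alpha_j$.

We use the following form of non-stationary phase. If $h$ is an amplitude, $\Phi$ is real, and $\Phi'\neq0$ on $\operatorname{supp}h$, then

$$\mathrm{p.v.}\!\int he^{it\Phi}d\alpha-\pi i\sum_j(\operatorname{Res}_{\alpha_j}h)\operatorname{sgn}\Phi'(\alpha_j)\,e^{it\Phi(\alpha_j)}=O(t^{-\infty}),\qquad t\to+\infty. \tag{3.1}$$

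To see this, take $\Phi$ as the integration variable near each pole and integrate by parts. Each constant is polynomial in $1/\min|\Phi'|$ and in finitely many derivatives of $\Phi$ and of the smooth factors of $h$.

Let $g$ be an amplitude supported in an arc of one sector, of length less than $\pi$. Choose a cutoff $\tilde\omega$ that equals one near this arc and is supported in a slightly larger such arc. Define

$$w[g]=\frac{i\tilde\omega(\psi)}{4\pi a}\Big[\mathrm{p.v.}\!\int g(\alpha)e^{i\nu\hat\alpha\cdot x}d\alpha-\pi i\sum_j(\operatorname{Res}_{\alpha_j}g)\operatorname{sgn}(\psi-\alpha_j)e^{i\nu\hat\alpha_j\cdot x}\Big]. \tag{3.2}$$

For a general amplitude we use a partition of unity. By (3.1), the choices made affect $w[g]$ only by rapidly decreasing functions.

Across $\psi=\alpha_j$, the function $w[g]$ jumps by $(2a)^{-1}\operatorname{Res}_{\alpha_j}g$ times the plane wave $e^{i\nu\hat\alpha_j\cdot x}$. Away from these rays, $L_1w[g]$ decreases rapidly. If $g$ has no poles, then stationary phase gives $w[g]=a^{-1}g(\psi)E(\nu r)+O(r^{-3/2})$.

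We also use the classical bound for Herglotz waves [1]:

$$\int_{|x|<\varrho}\Big|\int h(\alpha)e^{ik\hat\alpha\cdot x}d\alpha\Big|^2dx\le C\varrho k^{-1}\|h\|^2. \tag{3.3}$$

For fixed $\varrho$, it extends to large complex $k$ with bounded imaginary part, by expanding $e^{-(\operatorname{Im}k)\hat\alpha\cdot x}$ in a power series.

Write $v\simeq v'$ if $\varrho^{-1}\int_{1<r<\varrho}|v-v'|^2dx\to0$ as $\varrho\to\infty$.

**Lemma 3.1.** Let $m$ be bounded and measurable, and let $Q=\sqrt{\nu^2-\xi^2}$ with $\operatorname{Re}Q,\operatorname{Im}Q\ge0$. In the half-plane $x_2>0$,

$$\frac i{4\pi}\int_{\mathbb R}\frac{m(\xi)}Qe^{i(\xi x_1+Qx_2)}d\xi\simeq m(\nu\cos\psi)E(\nu r).$$

*Proof.* The part $|\xi|<\nu$ is a Herglotz wave with density $m(\nu\cos\alpha)$ on $(0,\pi)$. For smooth compactly supported densities the claim is stationary phase, and (3.3) extends it to $L^2$ densities.

Split the part $|\xi|>\nu$ at $|Q|=\varrho^{-3/4}$. The piece with small $|Q|$ is pointwise $O(\varrho^{-3/4})$. By Plancherel's theorem, the other piece has squared $L^2$ norm at most $C\int|Q|^{-3}d\xi=O(\varrho^{3/4})$. Both contribute $o(\varrho)$ to the integral over $r<\varrho$. ∎

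### 3.2 The canonical problem

Let the plane wave $e^{-ik\nu\hat\phi\cdot x}$ arrive in either sector. We assume that none of its rays is grazing or critical. By (2.5), this holds for every $\phi$ in (2.6).

The geometrical optics field $U^{\rm GO}$ is a finite sum of plane waves restricted to angular regions. An evanescent wave is kept on the quadrant between its face and the exterior normal at the tip. The field $U^{\rm GO}$ satisfies the transmission conditions. It is discontinuous only on these normals and on finitely many *shadow boundaries* $\psi=\psi_j$. On a shadow boundary it jumps by a multiple of $e^{ik\nu r}$, and its normal derivative does not jump.

**Theorem 3.2.** For $0<\arg k<\pi/2$ there is a unique $U\in H^1_{\rm loc}$ with $L_kU=0$ and $U-U^{\rm GO}\in L^2$. As $k\to1$ along the unit circle, $U$ converges in $H^1_{\rm loc}$.

For the limit, put $V=U-U^{\rm GO}$. There is a function $D=D(\cdot,\phi)$, bounded apart from simple poles at the shadow boundaries, such that

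$$V\simeq w[g]+a^{-1}(D-g)(\psi)E(\nu r) \tag{3.4}$$

for every amplitude $g$ with the same poles and residues as $D$. The functions $V$ and $w[g]$ have the same jumps on the shadow boundaries.

The proof occupies Sections 3.3 and 3.4.

### 3.3 The spectral functions

Let $\operatorname{Im}k>0$. An evanescent wave attached to the face $\{x_1>0,\ x_2=0\}$ has the form $e^{ik(px_1+i\kappa x_2)}$, where $x_2>0$ on the exterior side. Modify $U^{\rm GO}$ by deleting each such wave if $p>1$, and by extending it to the half-plane $x_2>0$ if $p<-1$. Call the result $U'$. It agrees with $U^{\rm GO}$ inside the wedge. Its jumps lie on finitely many half-lines and are $O(e^{-r\operatorname{Im}k})$.

Since $\nu\ge1$, for $0\le\mu<\operatorname{Im}k$ we have

$$-\operatorname{Im}\Big(\bar k\int(L_kv)\,\bar v\,e^{2\mu r}\Big)\ge(\operatorname{Im}k-\mu)\int a\big(|\nabla v|^2+|k|^2\nu^2|v|^2\big)e^{2\mu r}. \tag{3.5}$$

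Cut $U'$ off near the tip, lift its jumps, and apply the Lax–Milgram lemma. This gives a unique solution $U$ with $U-U'\in L^2$. It is holomorphic in $k$, and uniqueness gives $U(x;tk)=U(tx;k)$ for $t>0$.

By (3.5) and elliptic estimates at flat interfaces, $U-U'$ and its gradient are $O(e^{-\mu r})$ at infinity for every $\mu<\operatorname{Im}k$. By De Giorgi's theorem and rescaling, $U$ is bounded near the tip and $\nabla U=O(r^{\epsilon_0-1})$ there, for some $\epsilon_0>0$.

If $\arg k<\pi/2$, then $U'-U^{\rm GO}$ decays exponentially. This proves the first assertion of Theorem 3.2. If $\arg k$ is so small that $\kappa\operatorname{Re}k\ge\operatorname{Im}k$ for every evanescent wave, then $V=U-U^{\rm GO}$ and its gradient are also $O(e^{-\mu r})$.

On the faces $j=1,2$, take traces from inside the wedge and let the normal $\mathbf n$ point inwards. Define the spectral functions

$$d_j(p)=k\int_0^\infty Ve^{ikpr}dr,\qquad t_j(p)=\lambda\int_0^\infty(\partial_{\mathbf n}V)e^{ikpr}dr.$$

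The integrals converge when $\operatorname{Im}k>0$ and $\operatorname{Im}(k(p+1))>0$. They are holomorphic in $k$ and invariant under $k\mapsto tk$, so they do not depend on $k$.

By varying $\arg k$, we see that $d_j$ and $t_j$ are holomorphic in $\mathbb C\setminus(-\infty,-1]$. We also see that $(1+|p|)d_j$ and $t_j$ are bounded in every set

$$\Sigma_\epsilon=\{|p+1|\ge\epsilon,\ |\arg(p+1)|\le\pi-\epsilon\}.$$

**Lemma 3.3.** The functions $(1+|p|)d_j$ and $t_j$ extend to bounded continuous functions on $\operatorname{Im}p\ge0$. Put $\theta_c=\arccos(1/n)$. The extensions of $d_j$ and $t_j$ are analytic at $p=-n\cos\theta$ for every $\theta\in(0,\pi)$ that is not of the form $\theta_c-m\beta$ with an integer $m\ge0$.

*Proof.* Put

$$Y_j^+(\alpha)=t_j(n\cos\alpha)-i\lambda n\sin\alpha\;d_j(n\cos\alpha),\qquad Y_j^-(\alpha)=t_j(\cos\alpha)+i\sin\alpha\;d_j(\cos\alpha).$$

In each sector, measure $\psi$ from face 1. Take $\arg k$ small, and apply Green's identity to $V$ and $e^{ik\nu r\cos(\psi-\alpha)}$, with $\alpha$ real and close to the bisector. The integrals at infinity vanish by the decay of $V$. We obtain

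$$Y_1^+(\alpha)+Y_2^+(\beta-\alpha)=\Xi_+(\alpha),\qquad Y_1^-(\alpha)+Y_2^-(2\pi-\beta-\alpha)=\Xi_-(\alpha). \tag{3.6}$$

The same form of identity holds with the faces exchanged.

The terms $\Xi_\pm$ come from the jumps of $U^{\rm GO}$. Each shadow boundary in the sector contributes a multiple of $\tan\frac12(\alpha-\psi_j)$. Each normal, at $\psi_*=\pi/2$ or $\psi_*=3\pi/2-\beta$, contributes to $\Xi_-$ terms of the form

$$\frac{c_1+c_2\sin(\alpha-\psi_*)}{\kappa-i\cos(\alpha-\psi_*)}.$$

The poles of such a term are $\psi_*\pm(\pi/2+i\operatorname{arsinh}\kappa)$ modulo $2\pi$. Hence $\Xi_+$ and $\Xi_-$ are holomorphic and bounded on the respective half-strips

$$\Pi_+=\{0\le\operatorname{Re}\alpha\le\pi,\ \operatorname{Im}\alpha\le0\},\qquad \Pi_-=\{\pi-\tfrac\beta2\le\operatorname{Re}\alpha\le\pi,\ \operatorname{Im}\alpha\le0\}.$$

The identities (3.6) continue analytically to the interiors of these half-strips.

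The set $\cos\Pi_-$ lies in the closed second quadrant. The rest of the closed upper half-plane lies in some $\Sigma_\epsilon$. We may therefore take $p=\cos\alpha_-=n\cos\alpha_+$ with $\alpha_\pm\in\Pi_\pm$, and then $\operatorname{Re}\alpha_+\ge\pi/2$. We have

$$Y_1^-(\alpha_-)-Y_1^+(\alpha_+)=i(q_1+\lambda q_n)d_1(p),\qquad q_1=\sin\alpha_-,\quad q_n=n\sin\alpha_+.$$

Both $q_1$ and $q_n$ lie in the closed first quadrant, and $q_n^2-q_1^2=n^2-1$. Thus $|q_1+\lambda q_n|\ge c(1+|p|)$.

Consequently, (3.6) expresses $(1+|p|)d_1(p)$ and $t_1(p)$, with bounded continuous coefficients, through $\Xi_\pm$ and the values of $Y_2^\pm$. The latter involve the spectral functions at the two points

$$\cos(2\pi-\beta-\alpha_-)\qquad\text{and}\qquad n\cos(\alpha_+-\beta).$$

The first point stays in a fixed $\Sigma_\epsilon$. The second either has non-negative real part, or is a point of the closed upper half-plane for which $\operatorname{Re}\alpha_+$ has decreased by $\beta$. Induction on $\operatorname{Re}\alpha_+$ in steps of $\beta$, for both faces together, proves the first assertion.

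Now let $p=-n\cos\theta$. If $\theta>\theta_c$, then $p>-1$ and there is nothing to prove. If $\theta<\theta_c$, the second point above is $-n\cos(\theta+\beta)$, and it exceeds $-1$ when $\theta+\beta>\theta_c$. The same induction proves the second assertion. ∎

### 3.4 The diffraction coefficient

*End of the proof of Theorem 3.2.* Let $k=e^{i\tau}$ with $\tau>0$ small, and put $Q=\sqrt{k^2\nu^2-\xi^2}$ with $\operatorname{Im}Q>0$. In each sector, Green's formula represents $V$ as a sum of free-space layer potentials on the faces, the normals and the shadow boundaries.

In coordinates along a face, its potential on either side of the line $x_2=0$ is

$$\frac i{4\pi a}\int_{\mathbb R}\frac{m(\xi)}Qe^{i(-\xi x_1+Q|x_2|)}d\xi,\qquad m(\xi)=\pm t_j(\xi/k)\pm iak^{-1}Q\,d_j(\xi/k).$$

For $\xi<0$ the point $\xi/k$ is in the upper half-plane, and for $\xi>0$ it has positive real part. By Lemma 3.3, $m$ is uniformly bounded and converges as $\tau\to0$. The potentials on the normals have the same form, because their densities are multiples of $e^{-k\kappa r}$.

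The potential with jump $e^{ik\nu x_1}$ across a shadow boundary $\{x_1>0,\ x_2=0\}$ is

$$\tfrac12\mathbf 1_{x_1>0}\operatorname{sgn}(x_2)e^{ik\nu x_1}+\frac i{4\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{k\nu+Q\operatorname{sgn}x_1}{\xi Q}e^{i(\xi x_2+Q|x_1|)}d\xi. \tag{3.7}$$

Indeed, this tempered function has the required jump, and it and its $x_1$-derivative match across $x_1=0$.

Away from the pole in (3.7), all the integrands are dominated by $C|\nu^2-\xi^2|^{-1/2}$. This is locally integrable, and square integrable at infinity. By dominated convergence and Plancherel's theorem, $U$ converges in $L^2_{\rm loc}$ as $\tau\to0$. By Caccioppoli's inequality, it converges in $H^1_{\rm loc}$.

Now set $k=1$, and substitute $\xi=\nu\sin\alpha$ in (3.7). The part near the pole, together with the first term, is the expression (3.2) for a cutoff multiple of $\cot(\alpha/2)$, up to a rapidly decreasing function. Lemma 3.1 applies to everything else. This proves (3.4) and the assertion about jumps. ∎

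In the interior sector $0<\theta<\beta$, the proof gives

$$D(\theta)=-X_1(\theta)-X_2(\beta-\theta)+\sum_jc_j\cot\tfrac12(\theta-\psi_j), \tag{3.8}$$

where $X_j(\theta)=t_j(-n\cos\theta)+i\lambda n\sin\theta\;d_j(-n\cos\theta)$. The constant $c_j$ is non-zero whenever $U^{\rm GO}$ jumps at $\psi_j$.

**Lemma 3.4.** If $U^{\rm GO}$ has a jump inside the wedge, then $D\ne0$ almost everywhere on at least one of the intervals $(0,\beta/2)$ and $(\beta/2,\beta)$.

*Proof.* By Lemma 3.3, each $X_j$ is the boundary value of a function holomorphic for $\operatorname{Im}\theta>0$. It is analytic on $(0,\beta)$ except possibly at one point $\theta_1$, which is the same for both $j$.

If there is no such point, $D$ is meromorphic on $(0,\beta)$. If $\theta_1\ne\beta/2$, we can continue (3.8) around $\theta_1$ from above and around $\beta-\theta_1$ from below, so the pieces of $D$ are continuations of one another. If $\theta_1=\beta/2$, then $D$ is meromorphic on each half. In every case, the pole prevents $D$ from vanishing identically on a half whose closure contains it. ∎

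## 4 Construction of an approximate field

We return to the polygon. Throughout this section, $k$ ranges over $I_K=[K,K+b]$ and $K\to\infty$.

### 4.1 A frequency-averaged estimate

Put $\|v\|_{1,K}^2=\|v\|_{L^2}^2+K^{-2}\|\nabla v\|_{L^2}^2$, and let $\|\cdot\|_{-1,K}$ be the dual norm. For $f$ with $\langle x\rangle^2f\in H^{-1}$, let $\mathcal R_kf$ be the outgoing solution of $L_kv=f$, and let $\mathcal F_kf$ be its far field. By the standard limiting absorption principle, $\mathcal R_k$ is the boundary value of $L_k^{-1}$ from $\operatorname{Im}k>0$. Green's identity gives

$$\|\mathcal F_kf\|^2=8\pi\operatorname{Im}\int(\mathcal R_kf)\,\bar f\,dx. \tag{4.1}$$

The following lemma replaces a resolvent estimate. It is conservation of energy written in the frequency domain, in the manner of Kato [7].

**Lemma 4.1.** For a family $f_k$ of sources,

$$\|\mathcal F_kf_k\|_{L^2(I_K\times S^1)}\le CK^{-1/2}\sup_{k\in I_K}\big(\|f_k\|_{-1,K}+\|\partial_kf_k\|_{-1,K}\big).$$

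*Proof.* The operator $H=-(a\nu^2)^{-1}\nabla\cdot a\nabla$ is self-adjoint in $L^2(a\nu^2dx)$. For $f$ independent of $k$, (4.1) and Stone's formula give

$$\int_{I_K}\|\mathcal F_kf\|^2k\,dk\le C\big\|\mathbf 1_{I_K}(\sqrt H)(a\nu^2)^{-1}f\big\|_{L^2}^2\le C\|f\|_{-1,K}^2.$$

In general, write $f_k=f_K+\int_K^k\partial_{k'}f_{k'}\,dk'$ and use Minkowski's inequality. ∎

We call a family *negligible* if $\langle x\rangle^2f_k$ and $\langle x\rangle^2\partial_kf_k$ are $O(K^{-\infty})$ in $H^{-1}$.

Choose $r_0$ so that the discs $|x-P|<3r_0$ are disjoint and each meets only the two sides at its centre. Let $\chi_P$ be a radial cutoff, equal to one for $|x-P|\le r_0$ and to zero for $|x-P|\ge2r_0$. Let $\mathcal A_P$ be the annulus between these radii. Since $\nabla\chi_P$ is tangent to the sides, integration by parts gives

$$\|[L_k,\chi_P]z\|_{-1,K}\le CK\|z\|_{L^2(\mathcal A_P)}. \tag{4.2}$$

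### 4.2 Propagation of a diffracted wave

Fix a vertex $P$ and an amplitude $g$ supported in $S_P\setminus Z_0$, whose poles $\alpha_j$ satisfy (2.5). We treat two cases together:

- **(A)** $k\in I_K$ and $\operatorname{supp}g\subset\mathcal L$.
- **(B)** $k=K+z$ with $z$ fixed and $\operatorname{Im}z>0$, and $g$ is smooth with $\operatorname{supp}g\subset T$. In this case, "negligible" does not refer to $k$-derivatives.

**Cutoffs.** Put

$$M=\lceil(\log K)^2\rceil,\qquad\bar m=\max(m,M),\qquad\delta_m=\bar m^{-3s-5}.$$

Choose cutoffs $\omega_m$ and $\tilde\omega_m$ with $j$th derivatives $O(\delta_m^{-j})$, which are independent of $m$ for $m\le M$, as follows.

- The function $\omega_m$ vanishes within $3\delta_m$ of $Z_{\bar m}$ and equals one beyond $4\delta_m$.
- The function $\tilde\omega_m$ vanishes within $\delta_m$ of $Z_{\bar m}$ and equals one beyond $2\delta_m$. We then multiply it by a fixed cutoff that equals one near $\operatorname{supp}g$ and has slightly larger support.

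By (2.5), all these cutoffs equal one near the poles when $K$ is large. Moreover,

$$\|(1-\omega_0)g\|^2\le CM^s\delta_0M^{2s+4}=O(M^{-1}). \tag{4.3}$$

**Legs.** The ray leaving $P$ in the direction $\alpha$ meets the boundary at points $y_1,y_2,\dots$. Its *leg of generation $0$* is the chord $Py_1$. For $m\ge1$ it has two *legs of generation $m$*. One is the chord $y_my_{m+1}$. The other is the exterior half-line from $y_m$, which is the refracted ray, or the normal if the reflection is total.

Each leg carries a plane wave $e(x,\alpha)=A(\alpha)e^{ik\Phi(x,\alpha)}$, obtained from $e^{ikn\hat\alpha\cdot(x-P)}$ by (2.3). By Lemma 2.1, this wave is $O(\rho^m)$ on a bounded region around the leg, for some $\rho<1$. In case (A) the decay comes from the reflection coefficients, and in case (B) from $\operatorname{Im}k$. Each $\alpha$-derivative of $A$ or $\Phi$ costs at most a power of $m$.

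Let $J$ be a component of $S_P\setminus Z_{\bar m}$. As $\alpha$ runs over $J$, a given leg of generation $m$ sweeps out a region. We claim that each point $x$ of this region lies on exactly one such leg, with label $\alpha(x)$, and that on the supports of our cutoffs

$$\frac{\operatorname{Re}\partial_\alpha\Phi(x,\alpha)}{\alpha(x)-\alpha}\ge c. \tag{4.4}$$

On refracted legs the bound is $c\langle x\rangle$. In generation $0$ we consider only $|x-P|\ge r_0/2$.

For a chord, let $P_m$ be the $m$th mirror image of $P$. Then $\partial_\alpha\Phi=n|x-P_m|\sin(\alpha(x)-\alpha)$. For $m\ge1$, the point $P_m$ lies at distance at least $c$ behind the line of the side containing $y_m$, because the rays are not grazing. This gives (4.4).

For an exterior leg, place the side on $x_2=0$ and $P_{m-1}$ at $(0,-h)$, where $h\ge c$. In terms of the tangential variable $p$, we have $\Phi=px_1+hq_n+x_2q_1$. Hence $\partial_p^2\Phi\le-h/n-x_2$ for a refracted leg, and $\operatorname{Re}\partial_p^2\Phi\le-h/n$ for an evanescent one. Since $|dp/d\alpha|$ is bounded below, the claim follows.

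**Waves.** On the region swept out by the leg, define

$$\frac{i\,\tilde\omega_m(\alpha(x))}{4\pi\lambda}\Big[\mathrm{p.v.}\!\int_J\omega_mg\,e(x,\alpha)\,d\alpha-\pi i\sum_{\alpha_j\in J}(\operatorname{Res}_{\alpha_j}g)\operatorname{sgn}(\alpha(x)-\alpha_j)\,e(x,\alpha_j)\Big], \tag{4.5}$$

and extend this function by zero. Let $w_m$ be the sum of these functions over all $J$ and all legs of generation $m$. Put

$$W=(1-\chi_P)w_0+\sum_{m\ge1}w_m.$$

**Lemma 4.2.** After addition of a function supported in $\overline\Omega$ that is $O(K^{-\infty})$ in the Lipschitz norm there, together with its $k$-derivative, $W$ has the following properties.

(a) It jumps only across the legs of the rays $\alpha_j$. The jump is $(2\lambda)^{-1}(\operatorname{Res}_{\alpha_j}g)\,e(\cdot,\alpha_j)$, multiplied by $1-\chi_P$ in generation $0$.

(b) Apart from the layers produced by these jumps, $L_kW+[L_k,\chi_P]w_0$ is negligible.

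Also, $w_0-w[\omega_0g](k(x-P))$ is $O(K^{-\infty})$ on $\mathcal A_P$, together with its derivatives.

*Proof.* The bracket in (4.5) solves the Helmholtz equation away from the rays $\alpha_j$. Where $\tilde\omega_m(\alpha(x))\ne1$, the label $\alpha(x)$ is at distance at least $\delta_m$ from $\operatorname{supp}\omega_mg$.

Apply (3.1) and (4.4) there. We regard the factors $e^{-k\kappa x_2}$ on evanescent legs, and $e^{-(\operatorname{Im}k)\operatorname{Re}\Phi}$ in case (B), as part of the amplitude. The bracket and its derivatives in $x$ and $k$ are then

$$O\big(\bar m^{C_j}\rho^m(K\langle x\rangle)^{-j}\big)\qquad\text{for every }j.$$

There are $O(\bar m^s)$ intervals $J$. Hence the sum of all terms containing derivatives of the $\tilde\omega_m$ is negligible. The same estimate proves the last assertion.

It remains to consider the sides. For $m\le M$, the three waves meeting at $y_m$ have the same cutoffs, and the same label on the side. They therefore satisfy the transmission conditions, up to terms of the kind just estimated.

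For $m>M$ the cutoffs differ, but they all equal one near the poles, so the discontinuities still cancel on the side. The mismatch in the values is thus Lipschitz and is supported in the open sides. Its Lipschitz norm and the supremum of the mismatch in the conormal derivatives are $O(K^Cm^C\rho^m)$, as are their $k$-derivatives. Since $\rho^M=O(K^{-\infty})$, the sum over $m>M$ is $O(K^{-\infty})$. We remove the mismatch in the values with a fixed linear Lipschitz extension operator. ∎

### 4.3 Reduction to the trapped directions

**Lemma 4.3.** For every $\epsilon>0$ there are smooth amplitudes $g^T_{P,\phi}$, supported in $(S_P\cap T)\setminus Z_0$ and within $\epsilon$ of $D_P(\cdot,\phi)$ in $L^2(S_P\cap T)$, with the following property. Put

$$g_P^T(\alpha;k)=\sum_\phi c_{P,\phi}(k)g^T_{P,\phi}(\alpha),\qquad f_k=-\sum_P[L_k,\chi_P]\,\big(w[g_P^T](k(x-P))\big). \tag{4.6}$$

Then, with $C$ independent of $\epsilon$,

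$$\limsup_{K\to\infty}\big\|F_k-F_k^{\rm GTD}-\mathcal F_kf_k\big\|_{L^2(I_K\times S^1)}\le C\epsilon.$$

*Proof.* **Step 1: the amplitudes.** The open set $(\mathcal L\cup T)\setminus Z_0$ has full measure, and the interior poles lie in $\mathcal L\setminus Z_0$. By Theorem 3.2, we can therefore approximate each $D_P(\cdot,\phi)$ by amplitudes

$$g_{P,\phi}=g^{\rm ext}_{P,\phi}+g^{\mathcal L}_{P,\phi}+g^T_{P,\phi}$$

with the same poles and residues, so that the differences are uniformly bounded and tend to zero almost everywhere. The three parts are supported in the exterior sector, in $(S_P\cap\mathcal L)\setminus Z_0$ and in $(S_P\cap T)\setminus Z_0$, respectively.

Put $g_P=\sum_\phi c_{P,\phi}(k)g_{P,\phi}$. By Lemma 2.3 and bounded convergence, we can arrange that

$$\|D_P(\cdot,\phi)-g_{P,\phi}\|\le\epsilon,\qquad\sup_k\|F_k^{\rm GTD}-\mathcal K_kg\|\le\epsilon. \tag{4.7}$$

No ray leaving $P$ in a trapped direction escapes, so $\mathcal K_kg^T=0$.

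**Step 2: the approximate field.** Let $V_{P,\phi}$ be the function $V$ of Theorem 3.2 for the wedge at $P$. It has exponentially decaying jumps on the normals. Let $w^*_{P,\phi}$ be minus the evanescent part of $U^{\rm GO}$, multiplied by an angular cutoff that equals one near the normals and zero near the faces. It has the same jumps as $V_{P,\phi}$ on the normals, and it decays exponentially.

Let $W_{P,\phi}$ be the function of Lemma 4.2, case (A), for the amplitude $g^{\mathcal L}_{P,\phi}$. Define

$$\tilde u=u^{\rm GO}+\sum_{P,\phi}c_{P,\phi}(k)\Big(\chi_PV_{P,\phi}+(1-\chi_P)\big(w[g^{\rm ext}_{P,\phi}]+w^*_{P,\phi}\big)+W_{P,\phi}\Big).$$

Here $V_{P,\phi}$, $w[\cdot]$ and $w^*_{P,\phi}$ are evaluated at $k(x-P)$.

We claim that all jumps cancel. An edge of a beam is produced by an incident ray $\gamma$ that meets a vertex $P$. Near $P$, the neighbouring rays see only the tangent wedge. So the edges that $\gamma$ produces at $P$, and the jumps across them, are those of $A_\gamma e^{ik\ell_\gamma}U^{\rm GO}$ with $\phi=\phi_\gamma$. By (2.5), these edges never meet another vertex. Their jumps are carried along the later legs by the Fresnel coefficients.

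By Theorem 3.2 and Lemma 4.2(a), the correction terms have exactly the opposite jumps, in both values and derivatives. All the series involved converge absolutely, including the series of jumps, so the cancellation can be carried out term by term. Hence $\tilde u\in H^1_{\rm loc}$. By Lemma 4.2(b),

$$L_k\tilde u=-f_k+\sum_{P,\phi}c_{P,\phi}(k)[L_k,\chi_P]z_{P,\phi}+\text{negligible}, \tag{4.8}$$

where

$$z_{P,\phi}=\big(V_{P,\phi}-w[g_{P,\phi}]-w^*_{P,\phi}+w[(1-\omega_0)g^{\mathcal L}_{P,\phi}]\big)(k(x-P)).$$

**Step 3: the far field of $\tilde u$.** On a refracted leg, change the variable in (4.5) from $\alpha$ to the exterior direction $\theta$. Snell's law gives $|d\alpha/d\theta|=q_1/q_n$, and (2.3) gives

$$\lambda^{-1}(1+R)\,q_1/q_n=1-R.$$

The density in (4.5) therefore becomes $\omega_mg(\phi_\gamma)A_\gamma e^{ik\ell_\gamma}$, where $\gamma\in\Gamma_P(\theta)$ is the reversed ray. This is the corresponding term of (2.7), multiplied by $\omega_m$. The direct exterior waves give the terms of (2.7) that correspond to direct rays.

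Fix $k$ and a narrow cone around any direction. By (3.1) and the bounds used for (4.4), we may do two things in this cone, at the cost of an error $O(|x|^{-\infty})$. We may restrict all densities to nearby directions, and we may drop the cutoffs $\tilde\omega$.

Every beam of $u^{\rm GO}-e^{-ik\hat\theta_0\cdot x}$ that reaches infinity, including the one that forms the shadow, is a plane wave $e$ between two parallel edges. It can thus be written $\frac12(\operatorname{sgn}_1-\operatorname{sgn}_2)e$, where $\operatorname{sgn}_i$ indicates the side of the $i$th edge. The sign terms belonging to its two edges cancel it. The two poles attached to those edges have opposite residues, since each residue is a fixed multiple of the coefficient of its sign term.

There are finitely many beam directions. After multiplication by a fixed function with simple zeros at these directions, the densities of generation $m$ are $O(\bar m^{C_j}\rho^m)$ in every $C^j$ norm. Their sum is therefore a smooth function $\tilde F_k$. In the cone, $\tilde u-e^{-ik\hat\theta_0\cdot x}$ is a Herglotz wave with density $\frac{i}{4\pi}\tilde F_k$, cut off to nearby directions, up to $O(|x|^{-\infty})$. Hence it is outgoing, with far field $\tilde F_k$.

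On the supports of the $g^{\mathcal L}_{P,\phi}$, the Jacobians $|d\theta/d\alpha|$ are bounded. So Lemma 2.3 and (4.3), together with the bound $O(m^C\rho^m)$ for generations $m>M$, give

$$\sup_{k\in I_K}\|\tilde F_k-\mathcal K_kg\|\to0. \tag{4.9}$$

In particular, $F_k^{\rm GTD}\in L^2(S^1)$ for large $k$.

**Step 4: the residual.** By uniqueness, $F_k=\tilde F_k-\mathcal F_kL_k\tilde u$. By (3.4), (4.7), (3.3) and (4.3), the $L^2$ norm of $z_{P,\phi}$ on a slightly enlarged annulus is at most $(C\epsilon+o(1))K^{-1/2}$.

On that annulus $z_{P,\phi}$ has no jumps, and $L_kz_{P,\phi}=O(K^{-\infty})$. It is a function of $k(x-P)$, so $\partial_kz_{P,\phi}=k^{-1}(x-P)\cdot\nabla z_{P,\phi}$. Caccioppoli's inequality therefore gives the same bound for $\partial_kz_{P,\phi}$ on $\mathcal A_P$.

By (4.2) and Lemma 4.1, the last two terms of (4.8) produce a far field of norm at most $C\epsilon+o(1)$ in $L^2(I_K\times S^1)$. Together with (4.7) and (4.9), this proves the lemma. ∎

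## 5 The energy of the trapped rays

### 5.1 Radiation of the trapped wave

The source $f_k$ launches waves that ray theory confines to $\Omega$ for ever. We now show that all their energy nevertheless appears in the far field.

**Lemma 5.1.** Let $f_k$ be given by (4.6), and let $\varphi\in C_c^\infty(\mathbb R)$. As $K\to\infty$,

$$\int\varphi(k-K)\Big(\|\mathcal F_kf_k\|^2-\frac1\lambda\sum_P\|g_P^T(\cdot\,;k)\|^2\Big)dk\to0,\qquad\Big\|\int\varphi(k-K)\,\mathcal F_kf_k\,dk\Big\|\to0.$$

*Proof.* **Step 1: complex frequencies.** The family $f_k$ is holomorphic for $|\operatorname{Im}k|\le\eta_0$ and is supported in a compact subset of $\Omega$. By (3.3), $\|f_k\|_{L^2}\le CK^{1/2}$ when $k-K$ is bounded.

Let $\chi\in C_c^\infty(\mathbb R^2)$ equal one near $\overline\Omega$. For $0\le\operatorname{Im}k\le\eta_0$, put

$$h_1(k)=\int(\mathcal R_kf_k)\,\overline{f_{\bar k}}\,dx-\frac i{8\pi\lambda}\sum_P\int g_P^T(\alpha;k)\,\overline{g_P^T(\alpha;\bar k)}\,d\alpha,$$

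$$h_2(k)(\theta)=\int e^{-ik\hat\theta\cdot x}\,[\Delta,\chi]\mathcal R_kf_k\,dx.$$

These functions are holomorphic in the open strip and continuous up to the real axis. For real $k$, we have $h_2(k)=\mathcal F_kf_k$, and by (4.1) the number $8\pi\operatorname{Im}h_1(k)$ is the bracket in the statement.

The estimate (3.5) with $\mu=0$ holds for the polygon too, and it gives

$$\|\mathcal R_kf\|_{1,K}\le\frac{C\|f\|_{-1,K}}{K\operatorname{Im}k}. \tag{5.1}$$

Using also the dual form of (3.3), we obtain $|h_1(k)|+\|h_2(k)\|\le C/\operatorname{Im}k$.

Let $\zeta$ be a cutoff that equals one near $0$ and is supported in $(-\eta_0,\eta_0)$. Put $\tilde\varphi(x+iy)=(\varphi(x)+iy\varphi'(x))\zeta(y)$, so that $|\bar\partial\tilde\varphi|\le C|y|$. Stokes' theorem gives

$$\int\varphi(k-K)h_j(k)\,dk=2i\iint_{y>0}\bar\partial\tilde\varphi(z)\,h_j(K+z)\,dx\,dy,\qquad z=x+iy.$$

By dominated convergence, it suffices to prove that $h_j(K+z)\to0$ for each fixed $z$ with $0<\operatorname{Im}z<\eta_0$.

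**Step 2: ray tracing.** Let $k=K+z$, and let $W_P$ be the function of Lemma 4.2, case (B), for $g_P^T$. By that lemma, (3.3), (4.3) and (5.1),

$$\Big\|\mathcal R_kf_k-\sum_PW_P\Big\|_{1,K}=o(K^{-1/2}).$$

Outside $\overline\Omega$, each $W_P$ consists of evanescent waves only. Hence $h_2(k)\to0$.

For $h_1$ we must pair the $W_P$ with $\overline{f_{\bar k}}$. On the annulus $\mathcal A_{P'}$, with polar coordinates $(r,\psi)$ centred at the vertex $P'$, stationary phase gives

$$\overline{f_{\bar k}}=-2ink\,\chi_{P'}'(r)\,\overline{g^T_{P'}(\psi;\bar k)\,E(n\bar kr)}+O(K^{-1/2}).$$

Consider a chord of generation $m$ coming from $P$, where $m\ge1$ or $P\ne P'$. By stationary phase, its wave (4.5) equals

$$\lambda^{-1}(\omega_mg_P^TA)(\alpha(x))\,E(nk|x-P_m|)+O(\bar m^C\rho^mK^{-3/2}).$$

By convexity, none of the lines through $P_m$ with label in $J$ contains $P'$. Also $|P'-P_m|\ge c$. So on the support of $\omega_m$, the line of the chord stays at distance at least $c\delta_m$ from $P'$. The phase $|x-P_m|-|x-P'|$ therefore has gradient at least $c\delta_m$ in modulus. One integration by parts bounds the pairing by $C\bar m^C\rho^mK^{-1}$. The sum over all $m$ and $J$ tends to zero.

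There remain the terms with $m=0$ and $P=P'$. We have

$$E(nkr)\overline{E(n\bar kr)}=\frac1{8\pi nkr},\qquad-\int(1-\chi_P)\chi_P'\,dr=\frac12.$$

Using (4.3), these terms contribute

$$\frac i{8\pi\lambda}\sum_P\int g_P^T(\alpha;k)\,\overline{g_P^T(\alpha;\bar k)}\,d\alpha+o(1).$$

Thus $h_1(k)\to0$. ∎

### 5.2 Proof of Theorem 2.4

*Parts (i) and (ii).* In Lemma 5.1 we may replace $\varphi$ by the indicator function of $[0,b]$. For the first limit, this follows by squeezing, since both terms are non-negative and the second is bounded. For the second limit, it follows by approximation in $L^2$, since $\mathcal F_kf_k$ is bounded in $L^2$ on windows of fixed length by Lemma 4.1.

By the choice of the $g^T_{P,\phi}$, we have $\lambda^{-1}\sum_P\|g_P^T\|^2=\mathcal E(k)+O(\epsilon)$. Now apply Lemma 4.3, let $K\to\infty$, and then let $\epsilon\to0$.

*Part (iii).* If $n\sin(\pi/2N)\le1$, then $T$ is empty and $\mathcal E\equiv0$.

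Otherwise, let $P$ be a vertex at which exactly one of the two adjacent sides is illuminated. In the tangent wedge, a single family of rays enters. After finitely many reflections it is bounded by a shadow boundary inside the wedge. Its amplitude is non-zero, because the directions with $R=0$ lie in $Z_0$. So Lemma 3.4 applies to $D_P(\cdot,\theta_0)$.

The opening $\beta$ at $P$ is a positive multiple of $\pi/N$. Hence $S_P\cap T$ is open, non-empty and symmetric about the bisector. It meets both halves of $S_P$ in sets of positive measure, and therefore

$$e_0:=\frac1\lambda\int_{S_P\cap T}|D_P(\alpha,\theta_0)|^2\,d\alpha>0.$$

The direct ray to $P$ has $A_\gamma=1$ and $\ell_\gamma=-\hat\theta_0\cdot P$. Every other ray in $\Gamma_P(\theta_0)$ enters $\Omega$ at a point $y\ne P$, and so

$$\ell_\gamma\ge-\hat\theta_0\cdot y+n|P-y|>-\hat\theta_0\cdot P.$$

Thus the term of the direct ray cannot be cancelled in the absolutely convergent exponential sum (2.6). By Parseval's identity for such sums, the mean value of $\mathcal E$ over $k\in\mathbb R$ is at least $e_0$.

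Suppose that $\int_{K_j}^{K_j+b}\mathcal E\,dk\to0$ along some sequence. Pass to a subsequence along which every $e^{iK_j\ell_\gamma}$ converges. Then $\mathcal E(K_j+\cdot)$ converges uniformly to a function of the same form, in which each $A_\gamma$ is multiplied by a unimodular constant. This limit is real-analytic and vanishes on $[0,b]$, so it vanishes identically. But its mean value is again at least $e_0$, which is a contradiction. ∎

## 6 Concluding remarks

We have shown that the diffraction coefficient of the penetrable wedge governs high-frequency scattering by rational convex polygons in two ways. Through Keller's series, it gives the frequency-averaged amplitude for every $n>1$. Through (2.8), it gives the mean-square size of the remaining field. That remainder is absent exactly when $n\sin(\pi/2N)\le1$, whatever the contrast.

For a hexagonal cross-section with the index of ice, $n\approx1.31$, Keller's series is therefore correct in mean square. In the scalar model of an infinite column, incidence at an angle $\vartheta$ to the cross-sectional plane replaces $n$ by $(n^2-\sin^2\vartheta)^{1/2}/\cos\vartheta$. This exceeds $2$ once $\vartheta$ is larger than about $61^\circ$, and the series then fails.

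Theorem 2.4 holds on every frequency window of fixed length, but it does not assert convergence at each individual frequency. Even when $T$ is empty, there may be totally reflected periodic orbits, as in the hexagon, and we have not excluded a large error at their resonances. Nor do we treat irrational polygons or three-dimensional crystals. For irrational polygons, our method would first need an analogue of the exponential decay in Lemma 2.1(c).

## Appendix A Billiard estimates

*Proof of Lemma 2.1.*

(a) A sufficiently short piece of a trajectory meets only sides adjacent to one vertex. In a wedge of opening $\beta$ there are at most $\pi/\beta+1$ reflections. This gives the lower bound. The upper bound holds because each chord is no longer than the diameter.

(b) Unfold a trajectory that joins two vertices with at most $m$ reflections. It becomes a segment crossing at most $m+1$ copies of $\Omega$, and consecutive copies share a vertex. Its displacement is therefore a sum of at most $m+1$ vectors from the finite set $\{\sigma(P-P'):\sigma\in G,\ P,P'\text{ vertices}\}$. The number of such sums is polynomial in $m$.

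(c) Glue $2N$ copies of $\Omega$ to form the usual compact connected translation surface. On it, billiard trajectories with directions in $G\xi$ lift to straight lines of direction $\xi$. We use the theorem of Zemlyakov and Katok [17] (see also [13]): *if no segment of direction $\xi$ joins two vertices, then every half-line of direction $\xi$ that avoids the vertices is dense in the surface.*

Let $\xi\notin T\cup\bigcup_mZ_m$. The boundary of $T$ lies in $Z_0$, so $\operatorname{dist}(\xi,\Lambda)<\arcsin(1/n)$. Hence the surface has an open edge $\Sigma$, transversal to $\xi$, at which $|R|\le\rho_0<1$ for all directions near $\xi$.

We claim that there is a $t_0$ such that every segment of length $t_0$, with direction sufficiently close to $\xi$, crosses $\Sigma$. If not, there are segments that avoid $\Sigma$, whose lengths tend to infinity and whose directions tend to $\xi$. A subsequence converges locally uniformly to an infinite path of direction $\xi$.

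This path meets a vertex at most once, because $\xi\notin\bigcup_mZ_m$. It therefore contains a dense half-line, which crosses $\Sigma$ transversally. The approximating segments then cross $\Sigma$ too, which is a contradiction.

By the claim and (a), the product of the first $m$ reflection coefficients is $O(\rho^m)$ for some $\rho<1$, uniformly for initial directions in the $G$-orbit of a neighbourhood of $\xi$. Let $\mathcal L$ be the union of all these open sets. It is disjoint from $T$, where all the coefficients have modulus one. Uniformity on compact subsets follows by taking a finite subcover. ∎
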